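\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\S{\mathbf{S}}
\def\zero{\mathbf{0}}
\def\one{\mathbf{1}}
\def\conv{\operatorname{conv}}
\def\sgn{\operatorname{sgn}}
\def\dist{\operatorname{dist}}
\def\eps{\varepsilon}
\def\ct{\textsc{Colored Tverberg}}
\def\ppa{\mathrm{PPA}}

\title[Colorful linear programming and colored Tverberg partitions]{Colorful linear programming, colored Tverberg partitions, and counting modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The colorful Carath\'eodory theorem and Tverberg's theorem have recently been made constructive by a randomized polynomial algorithm. We study how far this tractability extends. The optimal colored Tverberg theorem of Blagojevi\'c, Matschke, and Ziegler concerns $(r-1)(d+1)+1$ points of $\R^d$, with at most $r-1$ points of each color. When $r$ is prime, it splits them into $r$ parts with intersecting convex hulls, no part repeating a color.

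We determine the complexity of the corresponding colorful linear programming problem for every $r$. It is $\ppa_r$-complete when $r$ is an odd prime. When $r$ is composite, the partition may fail to exist, and deciding its existence is NP-complete. Both results rest on the fact that colored point configurations can simulate arbitrary equivariant maps. On the positive side, we give a deterministic polynomial pivoting algorithm for the colorful Carath\'eodory problem with $3d+1$ colors. It computes Tverberg partitions and centerpoints within a factor $3$ of the sharp bounds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}

Call a set of colored points \emph{colorful} if it has at most one point of each color. Colorful linear programming, initiated by B\'ar\'any and Onn~\cite{BO97}, grew out of the following result.

\begin{theorem}[Colorful Carath\'eodory theorem~\cite{Bar82}]\label{thm:barany}
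If the origin lies in the convex hull of each of $d+1$ color classes in $\R^d$, then it lies in the convex hull of some colorful set.
\end{theorem}

Its best known consequence, through a construction of Sarkaria~\cite{Sar92}, is Tverberg's theorem~\cite{Tve66}: any $(r-1)(d+1)+1$ points of $\R^d$ can be split into $r$ parts whose convex hulls have a common point.

The central issue of the subject is to tell which existence theorems of this kind admit efficient algorithms. Meunier and Sarrabezolles~\cite{MS18} showed that the problem attached to a close relative of Theorem~\ref{thm:barany}, the Octahedron lemma, is PPAD-complete. They also turned B\'ar\'any's proof into a simplex method. The problems attached to Theorem~\ref{thm:barany} and to Tverberg's theorem were then placed in $\mathrm{PPAD}\cap\mathrm{PLS}$~\cite{MMSS17}. Very recently, Hajiaghayi~\cite{Haj26} solved both in expected polynomial time, by approximate sampling and mixed volume estimation.

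Two questions now come to the fore. One is whether randomness is needed. The other is whether tractability extends to the following strengthening of Tverberg's theorem. A \emph{rainbow $r$-partition} of a colored configuration is a family of $r$ pairwise disjoint colorful sets whose convex hulls have a common point. Points are indexed and are allowed to coincide.

\begin{theorem}[Optimal colored Tverberg theorem~\cite{BMZ15}]\label{thm:bmz}
Let $r$ be a prime. Every configuration of $(r-1)(d+1)+1$ colored points in $\R^d$, with at most $r-1$ points of each color, has a rainbow $r$-partition.
\end{theorem}

For each fixed $r\geq 2$, we consider the following problem. The dimension is part of the input.

\medskip
\noindent\ct$(r)$\\
\textbf{Input.} A configuration of $(r-1)(d+1)+1$ colored points in $\Q^d$, with at most $r-1$ points of each color.\\
\textbf{Task.} Find a rainbow $r$-partition, if there is one.
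\medskip

For $r=2$ the task is to find a Radon partition, which is linear algebra. We are not aware of any earlier complexity result for $r\geq 3$. The closest results are the PPA-completeness of the discrete ham sandwich problem~\cite{FG19} and the complete problems found for Papadimitriou's classes $\ppa_p$~\cite{Pap94}, the analogues of PPA modulo a prime $p$. These are a form of the Chevalley--Warning theorem~\cite{GKSZ20} and several Borsuk--Ulam and Tucker problems whose input is a circuit~\cite{FHSZ21}.

\subsection{Main contributions}\mbox{}

\medskip
\noindent\textbf{``Colors make Tverberg's theorem hard''.}
\smallskip

Our main result settles the complexity of \ct$(r)$ for all remaining values of $r$.

\begin{theorem}\label{thm:main}
Let $r\geq 3$ be fixed.
\begin{enumerate}
\item If $r$ is prime, then \ct$(r)$ is $\ppa_r$-complete.
\item If $r$ is composite, then some instances of \ct$(r)$ have no rainbow $r$-partition, and deciding whether an instance has one is \textup{NP}-complete.
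\end{enumerate}
\end{theorem}

Each class $\ppa_p$ contains PPAD. Thus a Tverberg partition into three parts is at least as hard to find as a Nash equilibrium once some disjoint pairs of points have to be separated. The second assertion contains a negative answer, for every composite $r$, to the question whether Theorem~\ref{thm:bmz} holds beyond primes~\cite[Problem 3.3]{BS18}. The two assertions are proved in Sections~\ref{sec:prime} and~\ref{sec:composite}.

\medskip
\noindent\textbf{``The affine theorem contains the topological one''.}
\smallskip

Theorem~\ref{thm:bmz} is proved by showing that every equivariant map between two particular spaces has a zero. Point configurations give very special maps, so this method might seem to prove much more than is needed. In Section~\ref{sec:simulation} we show that any equivariant map can be simulated by a configuration of higher dimension. The reason is that one color class, together with one extra dimension, can compute the positive part of a real number.

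\medskip
\noindent\textbf{``With three times as many colors, randomness is not needed''.}
\smallskip

\begin{theorem}\label{thm:algo}
There is a deterministic polynomial algorithm that, given $3d+1$ finite color classes in $\Q^d$, each with $\zero$ in its convex hull, finds a colorful set with $\zero$ in its convex hull.
\end{theorem}

Mulzer and Stein~\cite{MuSt18} needed $\Theta(d^2\log d)$ colors and time $d^{O(\log d)}$. Dutta and Pisula~\cite{DP26} made this time polynomial by using randomness. Theorem~\ref{thm:algo} yields a Tverberg partition of $N$ points into $\lceil N/(3d+3)\rceil$ parts, whereas the deterministic algorithm of Miller and Sheehy~\cite{MiSh10} reaches $N/(2(d+1)^2)$ parts in time $N^{O(\log d)}$. The algorithm is given in Section~\ref{sec:algo}.

\medskip
Two limits should be stated. We do not obtain a deterministic polynomial algorithm for exactly $d+1$ colors. Moreover, Theorem~\ref{thm:main} does not cover the B\'ar\'any--Larman version of the colored problem~\cite{BL92,Sob26}, which has $d+1$ classes of size $r$.

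\section{Colored configurations as circuits}\label{sec:simulation}

\subsection{A linear formulation}

Fix $r\geq 3$. Let $e_1,\ldots,e_r$ be the standard basis of $\R^r$, let $\one$ be its sum, and let $W=\R^r/\R\one$. We give $W$ the norm $\|x\|=\max_g x_g-\min_g x_g$, and $W^m$ the maximum of the norms of the components. In any coordinate space, $|x|$ is the $\ell_1$-norm. The symmetric group $\mathfrak S_r$ acts by $\pi e_g=e_{\pi(g)}$, and termwise on lists of vectors. The word \emph{equivariant} refers to this group.

A \emph{spike} is a vector $te_g$ with $t\geq 0$. A \emph{block} is a list of $r-1$ spikes with pairwise disjoint supports. Every element of $W$ is the sum of a block, as one sees by subtracting its smallest coordinate. If $r-1$ spikes have sum zero in $W$, then they all vanish, since their sum has a zero coordinate.

For $m\geq1$, put $D=(r-1)m$. Let $X_m$ be the set of lists $z=(z_0,z_1,\ldots,z_D)$ made of one spike followed by $m$ blocks, and let $\Sigma_m=\{z\in X_m:|z|=1\}$. A \emph{colorful system} consists of $m$ equations
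\begin{equation}\label{eq:system}
\sum_{i=0}^D c_{ji}z_i=0\quad\text{in }W,\qquad j=1,\ldots,m,
\end{equation}
with rational coefficients. A \emph{solution} is a nonzero $z\in X_m$ satisfying them.

The next lemma combines Sarkaria's construction with a padding argument from~\cite{BMZ15}.

\begin{lemma}\label{lem:equiv}
\ct$(r)$ and the problem of solving a colorful system are polynomially reducible to each other, both as search problems and as decision problems.
\end{lemma}

\begin{proof}
Given colored points $a_i\in\Q^d$, attach to each of them a spike $z_i=t_ie_{g_i}$. The $d+1$ equations
\begin{equation}\label{eq:sarkaria}
\sum_i z_i=0,\qquad \sum_i a_{ij}z_i=0\quad(j=1,\ldots,d)
\end{equation}
in $W$ say that $\sum_{i:\,g_i=g}t_i(1,a_i)$ does not depend on $g$. If $z\neq0$, the first coordinate of this vector is positive. Hence the nonzero solutions of~\eqref{eq:sarkaria} in which spikes of the same color have disjoint supports are, up to scaling, the rainbow $r$-partitions equipped with convex coefficients for a common point. Such coefficients are recovered from a partition by linear programming.

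Start from a colorful system. Take the columns of $(c_{ji})$ as points of $\Q^m$, with one color for $z_0$ and one for each block. Add a new color made of $r-1$ copies of the origin. There are now $(r-1)(m+1)+1$ points. The new block occurs only in the first equation of~\eqref{eq:sarkaria}. It can always be chosen to satisfy that equation, and it vanishes if all other spikes do. This gives one reduction.

Conversely, start from an instance with $c$ colors, so that $c>d+1$. Complete each color to a block and add a spike $z_0$. This introduces $(r-1)(c-d-1)$ new spikes. Split them into groups of $r-1$, and add to~\eqref{eq:sarkaria} one equation per group, saying that its sum is zero. These equations force the new spikes to vanish. The result is a colorful system with $m=c$.
\end{proof}

\subsection{Simulation of equivariant maps}

In the following proposition, the map $F$ may depend on an auxiliary input $I$.

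\begin{proposition}\label{prop:sim}
Fix $r\geq3$, $m\geq1$, and $\eps>0$. Let $F$ be an equivariant map from the rational points of $\Sigma_m$ to the unit ball of $W^m$, computable in polynomial time from $I$ and the point. Given $I$ and an integer $b\geq1$, one can build, in time polynomial in $b$ and the size of $I$, a colorful system whose first unknowns form a list $z\in X_m$ and which has the following properties.
\begin{enumerate}
\item[(a)] Every solution has $z\neq0$. If it is scaled so that $|z|=1$, there are rational points of $\Sigma_m$, all within distance $2^{-b}$ of $z$, whose images under $F$ have a convex combination of norm at most $\eps$. These points can be computed in polynomial time from a rational solution.
\item[(b)] Let $z\in\Sigma_m$ satisfy $|z_i|\geq1/(2D+2)$ for all $i$. If $F$ vanishes at all rational points within distance $2^{-b}$ of $z$, then $z$ extends to a solution.
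\end{enumerate}
\end{proposition}

The proof needs a way to run Boolean circuits on real inputs. A \emph{piecewise linear circuit} uses the constant $1$, additions, multiplications by rational constants, and the operation $s^+=\max(s,0)$. It can thus compute minima, maxima, and the truncation $[s]=\min(s^+,1)$. The lemma below is a variant of the bit extraction on shifted points used in~\cite{DGP09,CDT09}.

\begin{lemma}\label{lem:circuit}
Let $B\geq1$, and let a Boolean circuit compute a map $\Phi$ from $(2^{-B}\Z\cap[0,1))^q$ to $(2^{-B}\Z\cap[0,1])^{q'}$. One can build in polynomial time a piecewise linear circuit $C$ such that, for every $u\in[0,1/2]^q$,
$$C(u)=\sum_{k=0}^q c_k\Phi(v_k),\qquad 0\leq c_k\leq1,\qquad \max_k c_k=1.$$
Here $v_k$ is obtained by adding $2^{-B}k/(q+1)$ to each coordinate of $u$ and rounding down to $2^{-B}\Z$.
\end{lemma}

\begin{proof}
Let $T(s)=2\min(s,1-s)$. On $[0,1]$, the function $\rho(s)=\dist(s,2^{-B}\Z)$ is $2^{-B-1}$ times the $(B+1)$th iterate of $T$, so it has a small circuit. Put $M=(q+1)2^{B+2}$, and compute
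$$s_0=s,\qquad \beta_j=[M(s_{j-1}-2^{-j})],\qquad s_j=s_{j-1}-2^{-j}\beta_j\qquad(j=1,\ldots,B).$$
If $\rho(s)\geq1/M$, an induction shows that $|s_{j-1}-2^{-j}|\geq1/M$ and that $\beta_j$ is the $j$th binary digit of $s$.

For each $k$, apply this to the $q$ shifted coordinates, and evaluate the Boolean circuit with the gates $\min$ and $s\mapsto1-s$. All outputs lie in $[0,1]$. Let $\rho_k$ be the least value of $\rho$ on the shifted coordinates, and let $c_k=[M\rho_k-1]$. Replace each output bit $\beta$ by $\min(\beta,c_k)$. The bits are correct whenever $c_k>0$, so recombining them with powers of $2$ gives $c_k\Phi(v_k)$ in all cases. We sum over $k$.

The $q+1$ shifts of a coordinate are equally spaced modulo $2^{-B}$, at distance $4/M$. At most one of them has $\rho<2/M$. As there are only $q$ coordinates, some $k$ has $c_k=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sim}]
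We start with the unknowns $z\in X_m$ and no equation. We add \emph{gates}, each made of one block and one equation, and we finish with $m$ further equations. The outcome is therefore a colorful system.

\smallskip
\emph{Gates.} Let $x\in W$ be a rational linear combination of unknowns already present. A gate is a new block $(y_1,\ldots,y_{r-1})$ subject to one of the equations
\begin{align}
y_1+y_2+\cdots+y_{r-1}&=x,\label{eq:split}\\
y_1-y_2-\cdots-y_{r-1}&=x.\label{eq:relu}
\end{align}
As a vector of $\R^r$, the left side of~\eqref{eq:relu} has at most one positive coordinate and at most $r-2$ negative ones. Its second largest coordinate is thus zero. It must then equal $x-x_{(2)}\one$, where $x_{(2)}$ is the second largest coordinate of $x$. The supports being disjoint, we get
$$y_1=R(x):=(x-x_{(2)}\one)^+.$$
Both equations can be solved for every $x$, and both force the block to vanish when $x=0$. We shall use two properties of $R$:
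\begin{equation}\label{eq:R}
R(se_g)=s^+e_g\quad(s\in\R),\qquad \|R(x)-R(x')\|\leq2\|x-x'\|.
\end{equation}
The first holds because $r\geq3$. For the second, choose representatives such that all coordinates of $x'-x$ lie between $0$ and $\|x-x'\|$. Each coordinate of $R$ then changes by at most $\|x-x'\|$.

\smallskip
\emph{The circuit.} Put $q=(D+1)r$. Let $\delta\leq1/(2D+2)$ be a positive rational constant, to be fixed at the end. Put $K=\max(1/\delta,q+1)$ and $B=b+\lceil\log_2(4q/\delta)\rceil$. For a grid point $v\in X_m\setminus\{0\}$, represent each component of $F(v/|v|)$ by the vector of $[0,1]^r$ whose smallest coordinate is $0$, and round down to $2^{-B}\Z$. This defines $\Phi(v)$. At other grid points, set $\Phi(v)=0$. The map $\Phi$ has a Boolean circuit that can be built in polynomial time. Let $C$ be given by Lemma~\ref{lem:circuit}.

\smallskip
\emph{Modules.} For each $i\in\{0,\ldots,D\}$, we build a module that evaluates $C$ in a coordinate frame derived from $z_i$. Write $t_i=|z_i|$. Let $f_1=z_i$, and let $(f_2,\ldots,f_r)$ be the block of a gate~\eqref{eq:split} with $x=-z_i$. The sum of this block is $t_i\one-z_i$. Hence there is a permutation $\pi$, depending on $i$ and on the solution, such that
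$$f_l=t_ie_{\pi(l)}\qquad(l=1,\ldots,r).$$
For $l\neq h$, one gate computes
$$E_{lh}(x)=R(x+2Kf_l+Kf_h)-Kf_l.$$
Suppose that $x=\sum_k s_kf_k$, where any two of the $s_k$ differ by at most $K$. Then the two largest coordinates of the argument of $R$ are those of indices $\pi(l)$ and $\pi(h)$, in this order, and
\begin{equation}\label{eq:E}
E_{lh}(x)=(s_l-s_h)f_l.
\end{equation}

The rest of the module is a fixed sequence of gates. We describe it by what it computes when $|z|=1$ and $t_i\geq\delta$. Encode a real number $s$ by the vector $sf_1$. By~\eqref{eq:R}, gates can run any piecewise linear circuit on encoded numbers.

Write $z_j=\sum_l s_{jl}f_l$ in $\R^r$, so that $0\leq s_{jl}\leq1/\delta$. The vectors $E_{1h}(z_j)$ encode the differences $s_{j1}-s_{jh}$. From these the module computes $s_{jl}=\max_h(s_{jl}-s_{jh})$, and runs $C$ on
$$u=\frac\delta2\,(s_{jl})_{j,l}=\frac{\delta}{2t_i}\,\pi^{-1}z\in[0,1/2]^q.$$
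Let $w_{jl}\in[0,q+1]$ be the outputs, for $1\leq j\leq m$ and $1\leq l\leq r$. Let $x_{j1}$ be the vector encoding $w_{j1}$. For $l\neq1$, let $x_{jl}$ be the image under $-E_{l1}$ of the vector encoding $w_{jl}$. By~\eqref{eq:E}, $x_{jl}=w_{jl}f_l$. The output $O_i\in W^m$ of the module has components
$$O_{ij}=\sum_{l=1}^r\Big(R(x_{jl})-R\big(x_{jl}-(q+1)f_l\big)\Big).$$
The first property in~\eqref{eq:R} gives
\begin{equation}\label{eq:good}
O_i=t_i\,\pi C(u)\qquad\text{if $|z|=1$ and $t_i\geq\delta$.}
\end{equation}
When $t_i<\delta$ we know nothing about the $x_{jl}$, but the second property in~\eqref{eq:R} still gives
\begin{equation}\label{eq:bad}
\|O_i\|\leq2r(q+1)t_i.
\end{equation}
The last $m$ equations of the system are $\sum_iO_i=0$. There are polynomially many gates. The coefficients arise from polynomially many additions and multiplications by given constants, so they have polynomial size.

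\smallskip
\emph{Solutions.} If $z=0$, all blocks vanish one after the other. So every solution has $z\neq0$, and we scale it to $|z|=1$. Let $t_i\geq\delta$, and let $v_k$ and $c_{ik}$ be the points and coefficients that Lemma~\ref{lem:circuit} associates with $u$. Zero coordinates of $u$ remain zero in $v_k$, so $v_k\in X_m$. Moreover $|v_k-u|\leq q2^{-B}$ and $|u|\geq\delta/2$. Hence $v_k\neq0$, and the rational point $z^{ik}=\pi v_k/|v_k|$ of $\Sigma_m$ satisfies
$$|z^{ik}-z|\leq 2|v_k-u|/|u|\leq2^{-b}.$$
It is computable from the solution. Since $F$ is equivariant, $\|\pi\Phi(v_k)-F(z^{ik})\|\leq2^{-B}\leq\delta$. The last equations, together with~\eqref{eq:good} and~\eqref{eq:bad}, now yield
$$\Big\|\sum_{i:\,t_i\geq\delta}\ \sum_{k=0}^q t_ic_{ik}F(z^{ik})\Big\|\leq(q+1)\delta+2r(q+1)(D+1)\delta.$$
The coefficients on the left are nonnegative, with sum at least $1-(D+1)\delta\geq1/2$. We fix $\delta$ so that the right side is at most $\eps/2$. This proves (a).

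For (b), solve the gates in order, in any way. All $t_i$ are at least $\delta$ and all $F(z^{ik})$ vanish. Thus all $\Phi(v_k)$ vanish, and $O_i=0$ for every $i$ by~\eqref{eq:good}.
\end{proof}

\section{Links with counting modulo $p$}\label{sec:prime}

In this section $r=p$ is an odd prime. We index the coordinates by $\Z_p$ and write $\theta$ for the cyclic shift $e_g\mapsto e_{g+1}$.

Consider a directed graph on bit strings, described by circuits listing the in-neighbors and out-neighbors of each vertex. Call a vertex \emph{unbalanced} if its indegree and outdegree differ modulo $p$. The class $\ppa_p$ consists of the search problems reducible to the following one: given an unbalanced vertex, find another~\cite{Hol21}. The first assertion of Theorem~\ref{thm:main} is the conjunction of Propositions~\ref{prop:member} and~\ref{prop:hard}.

\subsection{\ct$(p)$ is in $\ppa_p$}

We turn the degree proof of Theorem~\ref{thm:bmz}, given in~\cite{BMZ11,VZ11}, into a graph.

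\begin{proposition}\label{prop:member}
\ct$(p)$ is in $\ppa_p$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:equiv}, it is enough to treat a colorful system~\eqref{eq:system}. Identify $W^m$ with $\R^D$ through a rational basis. The map $\theta$ has odd order, so its determinant is $1$. Put $a_i=(c_{1i}e_0,\ldots,c_{mi}e_0)\in W^m$. Define $b_i$ in the same way for the reference system whose $j$th equation says that $z_0$ plus the sum of the $j$th block is zero.

A \emph{placement} is a vector $g=(g_0,\ldots,g_D)\in\Z_p^{D+1}$ with $g_0=0$ and with distinct values inside each block. If $\zero\in\conv\{\theta^{g_i}a_i:0\leq i\leq D\}$, linear programming gives a solution of the system. The values of a block, followed by the value it omits, form a permutation of $\Z_p$. Let $\sgn(g)$ be the product of the signs of these $m$ permutations.

\smallskip
\emph{General position.} We use a symbolic perturbation, as in~\cite{EM90}. List the vectors $a_i$ and $b_i$ as $w_1,\ldots,w_{2D+2}$, and add $\eta_k^l$ to the $l$th coordinate of $w_k$, where $0<\eta_1\ll\eta_2\ll\cdots\ll1$. Consider the determinant of $D$ of these vectors, each multiplied by some power of $\theta$. It is a polynomial in the $\eta_k$. Its coefficients are the determinants obtained by keeping, in each column, the vector that multiplies one power $\eta_k^l$ with $0\leq l\leq D$.

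In each column the available vectors span $\R^D$. The polynomial is therefore nonzero, and its dominant coefficient is found greedily: by increasing $k$, keep the first vector that is linearly independent of those kept before. So the signs of all these determinants can be computed in polynomial time. They are realized simultaneously by arbitrarily small real values of the $\eta_k$. From now on $a_i$ and $b_i$ denote the perturbed vectors.

Let $x_0,\ldots,x_D$ be vectors, any $D$ of which are independent. Let $\chi(x_0,\ldots,x_D)$ be the common sign of the numbers $(-1)^j\det(x_0,\ldots,\widehat{x_j},\ldots,x_D)$ if they all have the same sign, and $0$ otherwise. By Cramer's rule, $\chi$ is the orientation of the simplex if it contains $\zero$, and is zero if it does not. An affine map from the boundary of a $(D+1)$-simplex to $\R^D$ has degree zero. For $D+2$ vectors in general position, this reads
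\begin{equation}\label{eq:cocycle}
\sum_{j=0}^{D+1}(-1)^j\chi(x_0,\ldots,\widehat{x_j},\ldots,x_{D+1})=0.
\end{equation}

\smallskip
\emph{The graph.} For a placement $g$, write $\alpha_i=\theta^{g_i}a_i$ and $\beta_i=\theta^{g_i}b_i$. For $0\leq k\leq D$, consider the simplex
$$\sigma(g,k)=(\beta_0,\ldots,\beta_k,\alpha_k,\ldots,\alpha_D).$$
Its facet $\tau$ obtained by deleting the term in position $j\in\{0,\ldots,D+1\}$ receives the \emph{weight} $\sgn(g)(-1)^{k+j}\chi(\tau)$. We regard facets of different simplices as different objects, and we sort those of nonzero weight into classes.
\begin{enumerate}
\item For $1\leq k\leq D$, the list $(\beta_0,\ldots,\beta_{k-1},\alpha_k,\ldots,\alpha_D)$ is a facet of $\sigma(g,k-1)$ and of $\sigma(g,k)$. These two facets form a class. Their weights are opposite.
\item Let $i\notin\{0,k\}$, and let $g'$ be obtained by replacing $g_i$ with the value omitted by its block. The facets of $\sigma(g,k)$ and $\sigma(g',k)$ that miss the index $i$ form a class. They are equal as lists and $\sgn(g')=-\sgn(g)$, so their weights are opposite.
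\item Let $k\geq1$. Adding a constant to $g_1,\ldots,g_D$ produces $p$ placements $g'$. The facets of the $\sigma(g',k)$ that miss the index $0$ form a class. They differ by powers of $\theta$, and a $p$-cycle is even, so their $p$ weights are equal.
\item Consider the facets $(\beta_0,\ldots,\beta_D)$ before the perturbation. If some block uses the value $0$, the reference equations force $z_0=0$ and then $z=0$, so the facet does not contain $\zero$. Otherwise they force all spikes to have the same length, so the facet is a nondegenerate simplex with barycenter $\zero$. Neither situation is affected by a small perturbation. Thus exactly $((p-1)!)^m$ of these facets have nonzero weight. Their weights are equal, since exchanging two values in a block reverses both $\sgn$ and $\chi$. We order them lexicographically and cut the list into classes of size $p$. The last class is nonempty and has fewer than $p$ elements.
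\item Each facet $(\alpha_0,\ldots,\alpha_D)$ is a class by itself.
\end{enumerate}

The vertices of the graph are the simplices and the classes. A facet of weight $+1$ gives an arc from its simplex to its class, and a facet of weight $-1$ gives an arc in the other direction. Neighbors can be listed in polynomial time. The simplices are balanced by~\eqref{eq:cocycle}. The last class of type (4) is a known unbalanced vertex, and every other unbalanced vertex is of type (5).

Such a vertex provides a placement $g$ with $\zero\in\conv\{\theta^{g_i}a_i\}$ for arbitrarily small perturbations. By compactness, the same holds without perturbation.
\end{proof}

\subsection{Reduction of \textsc{Polygon Tucker}}

Let $Q$ be the set of nonnegative vectors of $\R^p$ whose support is contained in a pair $\{g,g+1\}$. The set $P=\{y\in Q:|y|\leq1\}$ is a $p$-gon made of $p$ triangles around the origin. Its boundary is $\partial P=\{y\in Q:|y|=1\}$. The map $\theta$ rotates $P$ and has no fixed point on $\partial P$. Cutting each of the $p$ triangles into $4^\kappa$ equal triangles, by parallels to its sides, gives a triangulation $\mathsf T_\kappa$.

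\medskip
\noindent\textsc{Polygon Tucker}$(p)$\\
\textbf{Input.} A Boolean circuit giving each vertex $v$ of $\mathsf T_\kappa$ a label $\lambda(v)\in\Z_p$, with $\lambda(\theta v)=\lambda(v)+1$ on $\partial P$.\\
\textbf{Task.} Find a \emph{bad} triangle, namely one whose labels are not contained in a pair $\{g,g+1\}$.
\medskip

This problem is $\ppa_p$-complete, by a theorem of Filos-Ratsikas, Hollender, Sotiraki, and Zampetakis~\cite{FHSZ21}. The boundary condition can be enforced by overwriting labels, since an overwritten vertex reveals a violation of it.

\begin{proposition}\label{prop:hard}
\textsc{Polygon Tucker}$(p)$ is polynomially reducible to \ct$(p)$.
\end{proposition}

A labeling has only cyclic symmetry, whereas Proposition~\ref{prop:sim} requires the whole symmetric group. The next lemma bridges this gap. Consider the compact set
$$Y=\{y:\mathfrak S_p\to\partial P\ \mid\ y(\sigma\theta^{-1})=\theta y(\sigma)\text{ for all }\sigma\}\subseteq(\R^p)^{\mathfrak S_p}.$$
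The group $\mathfrak S_p$ acts on the ambient space by $(\pi y)(\sigma)=y(\pi^{-1}\sigma)$, and this action preserves $Y$.

\begin{lemma}\label{lem:sym}
There are an integer $m$ and an equivariant polynomial map $H:(\R^p)^{\mathfrak S_p}\to W^m$ with rational coefficients, both depending only on $p$, such that $H$ has no zero on $Y$.
\end{lemma}

\begin{proof}
Let $y\in Y$. Any $p$-cycle can be written $\pi=\sigma\theta\sigma^{-1}$, and then $(\pi y)(\sigma)=\theta y(\sigma)\neq y(\sigma)$. The stabilizer of $y$ thus contains no $p$-cycle. Its order is prime to $p$, so it is not transitive. The indicator vector of one of its orbits is a nonzero $w\in W$ fixed by the stabilizer.

By interpolation, some polynomial map sends $\pi y$ to $\pi w$ for all $\pi\in\mathfrak S_p$. Approximate its coefficients by rationals and average over the group. We get a rational equivariant polynomial map to $W$ that does not vanish at $y$. By compactness, finitely many such maps have no common zero on $Y$.
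\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Take $m$ and $H$ from Lemma~\ref{lem:sym}. After scaling, there is a constant $\eps>0$ with $3\eps\leq\|H\|\leq1$ on $Y$.

Let $\Lambda:P\to\R^p$ be affine on the triangles of $\mathsf T_\kappa$, with $\Lambda(v)=e_{\lambda(v)}$ at the vertices. We have $|\Lambda|=1$ everywhere and $\Lambda\theta=\theta\Lambda$ on $\partial P$. If $\Lambda(y)\notin Q$, any triangle containing $y$ is bad. The map $\Lambda$ is $2^{\kappa+1}$-Lipschitz on each triangle. It is so on all of $P$, because two points $y,y'$ are joined in $P$, through their coordinatewise minimum, by a path of length $|y-y'|$.

Away from bad triangles, $\Lambda$ maps a disk to a circle. We iterate this loss of dimension, an idea familiar from Dold's proof of the Borsuk--Ulam theorem~\cite{Dol83}. For $y\in Q$ and a spike $x=te_g$, define
$$y\star x=s\,\theta^g\Lambda(\theta^{-g}y/s),\qquad s=|y|+t,$$
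with $0\star0=0$. For $t=0$ the result does not depend on $g$, by the boundary condition. We have $|y\star x|=|y|+|x|$ and $(\theta y)\star(\theta x)=\theta(y\star x)$.

If two spikes $x,x'$ lie on the same ray, then
$$|y\star x-y'\star x'|\leq|s-s'|+2^{\kappa+1}\big(|y-y'|+|s-s'|\big)\leq2^{\kappa+3}\big(|y-y'|+|x-x'|\big).$$
The final bound also holds for spikes on different rays, by passing through the zero spike.

For $z\in\Sigma_m$, set
$$\psi(z)=(\cdots((z_0\star z_1)\star z_2)\cdots)\star z_D.$$
We say that $\psi(z)$ is \emph{defined} if all the successive products, including the last, lie in $Q$. If it is not defined, the computation exhibits a bad triangle. On its domain, $\psi$ takes values in $\partial P$, commutes with $\theta$, and is $2^{(\kappa+3)D}$-Lipschitz.

Call $z$ \emph{regular} if $\psi(\sigma^{-1}z)$ is defined for all $\sigma\in\mathfrak S_p$. In that case $\Psi(z):\sigma\mapsto\psi(\sigma^{-1}z)$ belongs to $Y$, and $\Psi(\pi z)=\pi\Psi(z)$. Put $F(z)=H(\Psi(z))$ at regular points and $F(z)=0$ elsewhere. This map is equivariant. It is computable in polynomial time, since $p$, $m$, and $H$ are fixed. For a suitable $b=O(\kappa+1)$, the values of $F$ at two regular points at distance at most $2^{1-b}$ differ by at most $\eps$.

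Apply Proposition~\ref{prop:sim} and Lemma~\ref{lem:equiv}. From a rainbow partition of the resulting instance, we compute the points given by property (a). If they were all regular, their images would have norm at least $3\eps$ and lie within $\eps$ of each other. Every convex combination would then have norm at least $2\eps$, which contradicts (a). So one of the points is not regular, and it yields a bad triangle.
\end{proof}

\begin{remark}[Proofs by descent]
A proof of the colored Tverberg theorem without topology has long been sought, see~\cite[Problem 3.4]{BS18}. Theorem~\ref{thm:barany} is proved by improving a colorful set one pivot at a time. A proof of Theorem~\ref{thm:bmz} of that kind, with a potential and improving steps computable in polynomial time, would put \ct$(p)$ in PLS. By Proposition~\ref{prop:hard}, this would imply $\mathrm{PPAD}\subseteq\ppa_p\subseteq\mathrm{PLS}$, already for $p=3$.
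\end{remark}

\section{Complexity for a composite number of parts}\label{sec:composite}

The space $\Sigma_m$ is the join of a set of $r$ points with $m$ copies of the $r\times(r-1)$ chessboard complex. Blagojevi\'c, Matschke, and Ziegler determined exactly when their topological method applies to it.

\begin{theorem}[{\cite[Section 4]{BMZ15}}]\label{thm:obstruction}
Let $r\geq2$ and $m\geq2$. There is a continuous equivariant map $\Sigma_m\to W^m\setminus\{0\}$ if and only if $r$ divides $((r-1)!)^{m-1}$.
\end{theorem}

By itself, the existence of such a map only shows that the method fails. Proposition~\ref{prop:sim} turns it into a point configuration.

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
A rainbow partition is checked by linear programming, so the decision problem is in NP.

A composite $r$ divides $((r-1)!)^2$, so Theorem~\ref{thm:obstruction} provides a map for $m=3$. Approximate it uniformly by a polynomial map with rational coefficients, average over the group, and scale. We obtain a fixed equivariant polynomial map $F_0$ and a constant $\eps>0$ with $3\eps\leq\|F_0\|\leq1$ on $\Sigma_3$.

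Let $\varphi$ be a Boolean formula in $k$ variables. For $z\in\Sigma_3$, let $\alpha(z)\in\{0,1\}^k$ consist of the first $k$ binary digits of the fractional part of $(2D+2)|z_0|$. Set $F(z)=0$ if $\alpha(z)$ satisfies $\varphi$, and $F(z)=F_0(z)$ otherwise. This map is equivariant, because $|z_0|$ is invariant. Choose $b=k+O(1)$ such that $(2D+2)2^{-b}<2^{-k-1}$ and such that $F_0$ varies by at most $\eps$ over a distance $2^{-b}$. Build the colorful system of Proposition~\ref{prop:sim}.

If $\varphi$ is unsatisfiable, then $F=F_0$. Any convex combination of values of $F$ taken within $2^{-b}$ of a point has norm at least $2\eps$. By (a), the system has no solution.

If $\alpha$ satisfies $\varphi$, choose $z\in\Sigma_3$ such that $(2D+2)|z_0|$ has binary expansion $1.\alpha_1\cdots\alpha_k1$ and the other spikes have equal lengths. Then $|z_i|\geq1/(2D+2)$ for all $i$, and $F$ vanishes within distance $2^{-b}$ of $z$. By (b), the system has a solution.

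Lemma~\ref{lem:equiv} completes the reduction. Applied to an unsatisfiable formula, it produces a configuration without a rainbow $r$-partition.
\end{proof}

\begin{remark}
The argument for unsatisfiable formulas applies to any $r\geq3$ and any continuous equivariant map $\Sigma_m\to W^m\setminus\{0\}$. Conversely, the left side of a colorful system without solutions is such a map. For a given $r$, the affine statement of Theorem~\ref{thm:bmz} in all dimensions is therefore equivalent to the nonexistence of these maps for all $m$.
\end{remark}

\section{A deterministic pivoting algorithm}\label{sec:algo}

We now prove Theorem~\ref{thm:algo}. The pivoting algorithms of~\cite{Bar82,BO97,MS18} measure how far the current colorful set is from the origin. We measure a determinant instead, which is a primal counterpart of Vaidya's volumetric barrier~\cite{Vai96}. Progress comes from a direction of positive curvature found by a trace argument, as in deterministic algorithms for discrepancy such as~\cite{PV23}.

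\subsection{The algorithm}

Let $n=3d+1$, and let $\S_1,\ldots,\S_n$ be the color classes. We may assume that $d\geq1$ and that all points are nonzero and integral, with Euclidean norm at most $\Delta\in\Z$. Put $\eta=10^{-6}n^{-4}$ and $\gamma=\eta^3/(n\Delta)$.

We maintain points $a_i\in\S_i$ and weights $t_i\geq0$. The aim is to make the weights exponentially large while $\sum_it_ia_i$ stays small. Define
$$A=I+\sum_it_i^2a_ia_i^T,\qquad V=\log\det A,\qquad \nu_i=(a_i^TA^{-1}a_i)^{1/2}.$$
Note that $\nu_i\leq\Delta$, that $t_i\nu_i\leq1$, and that $\sum_it_i^2\nu_i^2=\operatorname{tr}(I-A^{-1})\leq d$. For $x\in\R^n$, define
$$\ell(x)^2=\sum_i\nu_i^2x_i^2,\qquad L(x)=2\sum_it_i\nu_i^2x_i,\qquad M(x)=\sum_{i,j}t_it_jx_ix_j(a_i^TA^{-1}a_j)^2.$$

Start with arbitrary points $a_i\in\S_i$ and with $t=0$. Repeat the following.
\begin{itemize}
\item If $\zero\in\conv\{a_1,\ldots,a_n\}$, stop and output this set.
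\item If some $t_i$ is zero, perform an \emph{insertion} of the color $i$. Let $g=A^{-1}\sum_jt_j^3\nu_j^2a_j$, and replace $a_i$ by a point of $\S_i$ with $g\cdot a_i\leq0$. Choose a power of two $s$ with $\eta/2\leq s\nu_i\leq\eta$. Set $x_i=s$, and $x_j=-s\,t_j^2\,a_j^TA^{-1}a_i$ for $j\neq i$.
\item Otherwise, perform a \emph{move}. Find $x$ such that
\begin{equation}\label{eq:move}
\sum_ix_ia_i=\zero,\quad M(x)\leq\frac{d}{2d+1}\,\ell(x)^2,\quad L(x)\geq0,\quad \frac\eta2\leq\ell(x)\leq\eta.
\end{equation}
If $t+x$ has a negative entry, shorten $x$ until the smallest entry of $t+x$ is zero.
\item Replace $t$ by $t+x$, and round each entry up to a multiple of $\gamma$.
\end{itemize}

The point required by an insertion exists because $\zero\in\conv(\S_i)$. The replacement does not change $A$, since $t_i=0$.

The vector required by a move exists as well. The space of linear dependencies has dimension at least $2d+1$, and the Gram--Schmidt process gives $2d+1$ nonzero rational vectors in it that are pairwise orthogonal for $\ell^2$. The form $M$ is positive semidefinite, by Lemma~\ref{lem:taylor} below, and its trace relative to $\ell^2$ is $\sum_it_i^2\nu_i^2\leq d$. So one of these vectors satisfies the second condition of~\eqref{eq:move}. Multiplying it by a signed power of two ensures the last two.

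\subsection{Complexity analysis}

\begin{lemma}\label{lem:taylor}
For all $x$, we have $0\leq M(x)\leq\sum_{i:\,t_i>0}\nu_i^2x_i^2$. If $\ell=\ell(x)\leq1/6$, then replacing $t$ by $t+x$ gives a matrix $A'\preceq(1+3\ell)A$ and a value $V'$ with
$$V'-V\geq L(x)+\ell^2-2M(x)-30\ell^3.$$
\end{lemma}

\begin{proof}
Put $v_i=A^{-1/2}a_i$. Then $A^{-1/2}A'A^{-1/2}=I+E$, where
$$E=2G+G',\qquad G=\sum_it_ix_iv_iv_i^T,\qquad G'=\sum_ix_i^2v_iv_i^T.$$
In the Frobenius norm, $M(x)=\|G\|_F^2$. Write $G=UZ^T$, where $U$ and $Z$ have the columns $t_iv_i$ and $x_iv_i$ for the indices with $t_i>0$. Since $UU^T\preceq I$, we have $\|G\|_F\leq\|Z\|_F$. This is the first claim.

Next, $\|G'\|_F\leq\operatorname{tr}G'=\ell^2$. Hence
$$\|E\|_F\leq3\ell\leq\tfrac12,\qquad \operatorname{tr}E=L(x)+\ell^2,\qquad \tfrac12\|E\|_F^2\leq2M(x)+3\ell^3.$$
It remains to apply $\log(1+s)\geq s-s^2/2-|s|^3$, valid for $|s|\leq1/2$, to the eigenvalues of $E$.
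\end{proof}

\begin{lemma}\label{lem:step}
Each iteration keeps the weights nonnegative, changes $\sum_it_ia_i$ by a vector of Euclidean norm at most $1$, and replaces $A$ by a matrix $A'\preceq(1+7\eta)A$. An insertion multiplies each positive weight by at least $1-\eta$ and decreases $V$ by at most $240\eta^3$. A move increases $V$ by at least $\ell(x)^2/n-240\eta^3$.
\end{lemma}

\begin{proof}
The rounding does not decrease any weight, so it does not decrease $V$. It is a step with $\ell\leq\eta^3$, and it changes $\sum_it_ia_i$ by at most $\eta^3$. For a move, all claims now follow from~\eqref{eq:move} and Lemma~\ref{lem:taylor}, since $\ell^2-2M\geq\ell^2/(2d+1)$.

Consider an insertion of the color $i$. For $j\neq i$ we have $x_j=t_jh_j$, where $h_j=-s\,t_j\,a_j^TA^{-1}a_i$, and
$$\sum_{j\neq i}h_j^2=s^2a_i^TA^{-1}(A-I)A^{-1}a_i\leq s^2\nu_i^2\leq\eta^2.$$
This proves the claims on the weights. Put $\mu=\sum_{j\neq i}\nu_j^2x_j^2$. Since $t_j\nu_j\leq1$, we have $\mu\leq s^2\nu_i^2$, and thus $\ell(x)\leq2\eta$. Since $t_i=0$, Lemma~\ref{lem:taylor} gives $M(x)\leq\mu$. Therefore
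$$\ell(x)^2-2M(x)\geq s^2\nu_i^2-\mu\geq0\qquad\text{and}\qquad L(x)=-2s\,g\cdot a_i\geq0.$$
The claims on $A$ and $V$ follow from Lemma~\ref{lem:taylor}. Finally, $\sum_jx_ja_j=sA^{-1}a_i$, and this vector has norm at most $s\nu_i\leq\eta$ because $A\succeq I$.
\end{proof}

Some moves may be very short. The next lemma shows that this cannot last.

\begin{lemma}\label{lem:long}
Among any $2n+2$ consecutive iterations there is a move with $\ell(x)\geq\eta/(20n)$.
\end{lemma}

\begin{proof}
Suppose not. Every move among them has then been shortened, so it creates a zero weight and is not followed by a move. Hence at least $n+1$ of the iterations are insertions, and some color $i$ is inserted twice. Consider two successive insertions of $i$, and let $\nu$ be the value of $\nu_i$ used in the first. Just after it, $t_i\geq\eta/(2\nu)$.

There are fewer than $3n$ iterations before the second. During these, $a_i$ is unchanged and $\nu_i\geq\nu/2$, because $(1+7\eta)^{3n}\leq4$. Each insertion multiplies $t_i$ by at least $1-\eta$. Each move subtracts at most $\ell(x)/\nu_i\leq\eta/(10n\nu)$ from it. Just before the second insertion we thus have
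$$t_i\geq\frac\eta\nu\left(\frac{(1-\eta)^{3n}}2-\frac3{10}\right)>0,$$
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algo}]
Initially $V=0$. By Lemmas~\ref{lem:step} and~\ref{lem:long}, every run of $2n+2$ iterations increases $V$ by at least
$$\frac{\eta^2}{400n^3}-720n\eta^3\geq\frac{\eta^2}{800n^3}.$$

Suppose that $\zero\notin\conv\{a_1,\ldots,a_n\}$ after $k$ iterations. The distance from $\zero$ to this polytope is its distance to the affine hull of at most $d$ linearly independent points $a_i$. Its square is the Gram determinant of these points, which is a positive integer, divided by the Gram determinant of their differences with one of them. The distance is therefore at least $(2\Delta)^{-d}$.

The vector $\sum_it_ia_i$ has norm at most $k$, so $\sum_it_i\leq k(2\Delta)^d$. Consequently
$$V\leq d\log\big(1+k^2(2\Delta)^{2d+2}\big).$$
Comparing with the linear growth of $V$, we see that $k$ is bounded by a polynomial in $d$ and $\log\Delta$. The weights are multiples of $\gamma$ bounded by $k(2\Delta)^d$, so they have polynomial size. Each iteration consists of one linear program and some rational linear algebra on these data.
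\end{proof}

\subsection{Applications}

\begin{corollary}
The following tasks can be performed in deterministic polynomial time, the dimension being part of the input.
\begin{enumerate}
\item Given $d+1$ color classes in $\Q^d$, each with $\zero$ in its convex hull, find a set with at most three points of each color and with $\zero$ in its convex hull.
\item Given $N$ points of $\Q^d$, split them into $\lceil N/(3d+3)\rceil$ parts whose convex hulls have a common point, and find such a point. Every closed halfspace containing it contains at least $N/(3d+3)$ of the points.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take three copies of each class. For (2), let $r=\lceil N/(3d+3)\rceil$, so that $N\geq3(r-1)(d+1)+1$. To each point $a$, attach the color class
$$\{(e_g,a_1e_g,\ldots,a_de_g):1\leq g\leq r\}\subseteq W^{d+1},$$
whose sum is zero. The space $W^{d+1}$ has dimension $(r-1)(d+1)$. Theorem~\ref{thm:algo} thus gives a nonzero list of spikes satisfying~\eqref{eq:sarkaria}, hence the parts and their common point. Unused points are assigned arbitrarily. A closed halfspace containing the common point meets every part.
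\end{proof}

\end{document}
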